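\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\renewcommand{\paragraph}[1]{\subsubsection*{#1}}

\title{Optimal Distortion of Finite Metrics in Even Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every metric space on $n$ points embeds into $\ell_p^d$ with distortion
$O(d\,n^{2/d})$, for all $d$ and $p$ and with an absolute constant. This removes the
logarithmic factors from Matou\v{s}ek's bound of 1990 and determines the worst-case
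distortion in $\R^d$ for every fixed even $d$: it is $\Theta(n^{2/d})$. We also show that
for $d\ge5$ linear maps cannot attain this order, even on Euclidean point sets.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $(X,\rho)$ be a finite metric space. A map $f$ from $X$ to a normed space has
\emph{distortion} at most $D$ if, after rescaling,
\[
\rho(x,y)/D\le\|f(x)-f(y)\|\le\rho(x,y)\qquad\text{for all }x,y\in X .
\]
We write $D_d(n)$ for the least $D$ such that every $n$-point metric space embeds into
Euclidean $\R^d$ with distortion $D$. Without a restriction on the dimension, the
worst-case distortion is $\Theta(\log n)$, by Bourgain's theorem~\cite{Bou} and the
lower bound of Linial, London and Rabinovich~\cite{LLR}. We are concerned with
dimensions below $\log n$, and above all with fixed $d$. See~\cite{Nao} for a survey of
the area.

\paragraph{Fixed Dimension.}
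Matou\v{s}ek~\cite{Mat} proved that $D_1(n)$ and $D_2(n)$ are of order $n$, and that for
fixed $d\ge3$
\begin{equation}\label{eq:matousek}
c_d\,n^{1/\lceil d/2\rceil}\le D_d(n)\le C_d\,n^{2/d}(\log n)^{3/2}.
\end{equation}
The lower bound is topological and already holds for subsets of Euclidean space. For the
upper bound one applies Bourgain's embedding and then projects onto a random
$d$-dimensional subspace. The first step costs $\log n$. The second costs
$n^{2/d}\sqrt{\log n}$, which is therefore the bound for Euclidean point sets. For even
$d$ the powers of $n$ in \eqref{eq:matousek} agree, and the problem left is the
logarithmic gap. To our knowledge the order of $D_d(n)$ has not been determined for any
$d\ge3$. The corresponding computational problem is hard to approximate within
$n^{\Omega(1/d)}$~\cite{MS}.

\paragraph{Growing Dimension.}
Abraham, Bartal and Neiman~\cite{ABN} showed that distortion $O(\log n)$ can be achieved
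in $\ell_p^{O(\log n)}$ for every $p$. For smaller $d$ they obtained a trade-off of the
form $n^{O(1/d)}\log n$. The factor $\log n$ is necessary at $d\approx\log n$, and in
their bound it stays as the dimension decreases.

\paragraph{Contribution.}
We prove the bound $O(d\,n^{2/d})$ for every $d$. It closes the gap in
\eqref{eq:matousek} for all even $d$; for instance, $D_4(n)=\Theta(\sqrt n)$. For odd
$d\ge3$ it removes the logarithmic factor from the upper bound, but does not determine
$D_d(n)$. The embedding is produced as follows.

\begin{algorithm}\label{alg}
Take as coordinates $d$ independent copies of the random Lipschitz function of
Section~\ref{sec:function}. As long as two points are mapped too close to each other,
redraw the random variables located near one of the two points, at one suitable scale.
\end{algorithm}

Several ingredients have precedents. Charging a Lipschitz constant to the growth of
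balls, so that the charges telescope over the scales, is an idea
from~\cite{FRT,KLMN,ABN}. The heights in our construction are a multiplicative form of the
truncated exponential variables of~\cite{Bar,ABN}, and maxima of shifted variables are
used in~\cite{MPX}. Descending to a doubling ball is standard in the analysis of
non-doubling measures~\cite{Tol}. The resampling analysis uses the tables and witnesses
of Moser and Tardos~\cite{MT}. Redrawing only some variables of an event was studied by
Harris and Srinivasan~\cite{HS}, and the local lemma has been used to lower the dimension
of embeddings, e.g., in~\cite{NN}. Our proof of the upper bound is self-contained.

\section{A Guide to the Main Results}\label{sec:guide}

We first state the results and explain how the proof is put together.

\begin{theorem}[see Corollary~\ref{cor:pairs}]\label{th:intro-main}
There is an absolute constant $C$ such that, for all integers $n\ge 2$, $d\ge1$ and all
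$p\in[1,\infty]$, every $n$-point metric space embeds into $\ell_p^d$ with distortion at
most $C\,d\,n^{2/d}$.
\end{theorem}

For $d=\lceil\log n\rceil$ this recovers distortion and dimension $O(\log n)$, as
in~\cite{ABN}. For $d=o(\log n)$ it is asymptotically smaller than $n^{2/d}\log n$.
Together with Matou\v{s}ek's lower bound, recalled in Proposition~\ref{prop:flores}, it
gives the following.

\begin{corollary}\label{cor:even}
For every fixed even $d$ we have $D_d(n)=\Theta(n^{2/d})$. The order is the same if only
$n$-point subsets of Euclidean space are to be embedded.
\end{corollary}

The quantity $n^2$ enters only as the number of pairs. If we ask for just some of the
distances to be preserved, we obtain a statement that is sharp in every dimension.

\begin{theorem}[see Corollary~\ref{cor:pairs} and Proposition~\ref{prop:borsuk}]
Given any $m$ pairs of points in a finite metric space, there is a $1$-Lipschitz map to
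$\ell_p^d$ that shrinks none of these pairs by a factor of more than $C\,d\,m^{1/d}$. For
every fixed $d$, even or odd, the order $m^{1/d}$ is best possible.
\end{theorem}

For Euclidean point sets and a constant distortion close to $1$, the linear maps of
Johnson and Lindenstrauss~\cite{JL} have optimal target dimension up to a constant factor,
even among nonlinear maps~\cite{LN}. In fixed dimension, nonlinear maps do strictly
better.

\begin{theorem}[see Theorem~\ref{th:linear}]
For fixed $d\ge5$ there are $n$-point Euclidean sets on which every linear map to $\R^d$
has distortion $\Omega\big(n^{2/d}(\log n)^{1/2-2/d}\big)$.
\end{theorem}

The proof of Theorem~\ref{th:intro-main} has two parts. In Section~\ref{sec:function} we
build a random function $g\colon X\to\R$ whose Lipschitz constant is always bounded by
an absolute constant. For each pair $x,y$, the quotient $(g(x)-g(y))/\rho(x,y)$ has
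density $O(d\cdot32^j)$. Here $j$ is the \emph{level} of the pair. It records that the
variables responsible for the pair sit in a ball containing roughly a fraction
$2^{-11dj}$ of the space.

The factor $32^j$ is too large for a union bound over all pairs. Some such loss is
unavoidable: on an expander, a $1$-Lipschitz function keeps most points within $O(1)$ of
each other, although most distances are of order $\log n$. However, pairs of high level
can be repaired by redrawing variables in a very small part of the space.
Section~\ref{sec:tools} provides a resampling lemma suited to this situation, and
Section~\ref{sec:embedding} applies it. The lower bounds are in
Sections~\ref{sec:lower} and~\ref{sec:linear}.

\section{Notation and a Resampling Tool}\label{sec:tools}

Throughout, $(X,\rho)$ is a metric space with $n\ge2$ points, $B(x,s)$ is the closed ball
of radius $s$ around $x$, and $|\cdot|$ is the Euclidean norm. A \emph{pair} is a
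two-element subset of $X$.

Let $(U_i)_{i\in I}$ be finitely many independent real random variables, and let $\cE$ be
a finite set. Suppose that for each $e\in\cE$ we are given an event $A_e$, sets
$\emptyset\ne P(e)\subseteq S(e)\subseteq I$, a number $\pi(e)\ge0$ and an integer
\emph{level} $j(e)\ge0$, such that
\begin{itemize}
\item $A_e$ is determined by the variables in $S(e)$;
\item whatever values are given to the variables in $S(e)\setminus P(e)$, the probability
of $A_e$ with respect to the variables in $P(e)$ is at most $\pi(e)$.
\end{itemize}
We write $e'\to e$ if $P(e')\cap S(e)\ne\emptyset$. In particular $e\to e$.

\begin{lemma}\label{le:resample}
Suppose that for some $b\ge2$
\begin{equation}\label{eq:conditions}
\sum_{e\in\cE}b^{-j(e)}\pi(e)\le\frac14
\qquad\text{and}\qquad
\sum_{e'\colon e'\to e}b^{j(e')}\pi(e')\le\frac14\quad\text{for all }e\in\cE .
\end{equation}
Then there is an outcome in which none of the events $A_e$ occurs.
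\end{lemma}

Note that the second condition restricts the events that can \emph{disturb} a given
event. A single redrawing may still disturb events of large total probability.

\begin{proof}
For every $i\in I$ take independent copies $U_i^{(0)},U_i^{(1)},\dots$ of $U_i$, and start
with the values $U_i^{(0)}$. If some $A_e$ occurs, make a \emph{step}: take the first such
$e$ in a fixed order of $\cE$, and advance every variable in $P(e)$ to its next copy. The
step has \emph{label} $e$ and level $j(e)$. Stop with success when no event occurs. Stop
with failure immediately after a step that raises the number of steps of some level $j$
above $b^j$. There are finitely many levels, so the procedure stops. We show that it fails
with probability at most $1/2$.

For a given step, consider the smallest set of steps that contains it and has the
following property: if it contains a step with label $e$, then it contains all earlier
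steps whose label $e'$ satisfies $e'\to e$. List the labels of these steps in their order
in time. We call the resulting sequence $(e_1,\dots,e_{K+1})$ the \emph{witness} of the
given step. It satisfies:
\begin{enumerate}
\item[(W1)] for every $u\le K$ there is $u'>u$ with $e_u\to e_{u'}$;
\item[(W2)] for every $j$, at most $b^j$ of the terms $e_1,\dots,e_K$ have level $j$.
\end{enumerate}
The first property follows from minimality and the second from the stopping rule. The
witness of the $k$-th step with label $e$ ends with $e$ and contains $e$ exactly $k$
times. Thus different steps have different witnesses.

Fix a sequence $(e_1,\dots,e_{K+1})$. Let $a(u,i)$ be the number of $u'<u$ with
$i\in P(e_{u'})$, and let $F_u$ be the event that $A_{e_u}$ holds for the values
$U_i^{(a(u,i))}$, $i\in S(e_u)$. If the sequence is a witness, then all $F_u$ occur.
Indeed, every step that advanced a variable of $S(e_u)$ before the step corresponding to
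$e_u$ belongs to the witness. For $i\in P(e_1)$, the copy $U_i^{(a(1,i))}$ is not read by
$F_2,\dots,F_{K+1}$. Integrating over these copies first gives
\[
\Prob(F_1\cap\dots\cap F_{K+1})\le\pi(e_1)\,\Prob(F_2\cap\dots\cap F_{K+1}).
\]
The same argument applies in turn to $F_2,F_3,\dots$. Hence the sequence is a witness with
probability at most $\prod_{u=1}^{K+1}\pi(e_u)$.

Now sort $e_1,\dots,e_K$ by increasing level. By (W2), a term of level $j$ is in position
at most $1+b+\dots+b^j\le2b^j$. Consequently
\[
K!\le\prod_{u=1}^K2b^{j(e_u)},\qquad\text{and so}\qquad
\prod_{u=1}^K\pi(e_u)\le\frac1{K!}\prod_{u=1}^K2b^{j(e_u)}\pi(e_u).
\]
Fix $K$ and $e_{K+1}=e$, and sum the last product over all sequences with (W1), choosing
$e_K,e_{K-1},\dots,e_1$ in this order. When $e_u$ is chosen there are $K+1-u$ later terms,
so by \eqref{eq:conditions} this choice contributes a factor of at most $(K+1-u)/2$. The
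sum is therefore at most $K!\,2^{-K}$.

It follows that the expected number of steps with label $e$ is at most
$\pi(e)\sum_{K\ge0}2^{-K}=2\pi(e)$. If $N_j$ denotes the number of steps of level $j$,
then by Markov's inequality the procedure fails with probability at most
\[
\sum_{j}b^{-j}\,\E N_j\le2\sum_{e\in\cE}b^{-j(e)}\pi(e)\le\frac12 .\qedhere
\]
\end{proof}

\section{A Random Lipschitz Function}\label{sec:function}

In this section $\theta>0$ is a parameter, and $\mu$ is a measure on $X$ that gives
positive mass to every point and has $\mu(X)\le1$. We abbreviate
\[
\mu(z,s):=\mu(B(z,s)),\qquad v(z,s):=\mu(z,s)^\theta\in(0,1].
\]
Both are nondecreasing in $s$. The set of \emph{scales} is $\cR:=\{16^i\mid i\in\Z\}$.

\subsection{The Construction}

Fix $r\in\cR$. Go through the points $c\in X$ in order of nonincreasing $\mu(c,r)$, and
declare $c$ a \emph{center} at scale $r$ if $B(c,r)$ is disjoint from the balls of radius
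$r$ around the centers found so far. Then:
\begin{enumerate}
\item[(C1)] the balls of radius $r$ around the centers are pairwise disjoint;
\item[(C2)] for every $x\in X$ there is a center $c$ with $\rho(x,c)\le2r$ and
$\mu(c,r)\ge\mu(x,r)$.
\end{enumerate}
A center $c$ is \emph{active} at scale $r$ if
\[
\kappa_{c,r}:=\frac{\mu(c,r)}{\mu(c,260r)}\le\frac12 .
\]
This requires a point whose distance from $c$ lies in $(r,260r]$. So only finitely many
combinations $(c,r)$ are active. For each of them let $U_{c,r}$ be uniformly distributed on
$[\kappa_{c,r},1]$, all independently, and define the \emph{height}
\[
H_{c,r}:=\big(\mu(c,r)/U_{c,r}\big)^\theta\in\big[v(c,r),\,v(c,260r)\big].
\]
At a point $z$, we compare this height with the deterministic \emph{threshold}
\[
t_{c,r}(z):=\frac2r\int_{r/2}^{r}v\big(z,\,s+a_{c,r}(z)\big)\,ds,
\qquad a_{c,r}(z):=300\max\{\rho(z,c)-2r,\,0\}.
\]
Finally we put
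\[
g_r(z):=r\cdot\max\Big(\{0\}\cup\{H_{c,r}-t_{c,r}(z)\mid c\text{ active at scale }r\}\Big),
\qquad g:=\sum_{r\in\cR}g_r .
\]
The sum has finitely many nonzero terms, and $0\le g_r\le r$.

\begin{lemma}\label{le:local}
If $\rho(z,c)\ge3r$, then $H_{c,r}\le t_{c,r}(z)$. Hence $g_r(z)$ depends only on the
variables $U_{c,r}$ with $\rho(z,c)<3r$.
\end{lemma}

\begin{proof}
We have $a_{c,r}(z)\ge100\rho(z,c)\ge\rho(z,c)+260r$. So every ball occurring in the
definition of $t_{c,r}(z)$ contains $B(c,260r)$, and
$t_{c,r}(z)\ge v(c,260r)\ge H_{c,r}$.
\end{proof}

\subsection{The Lipschitz Constant}

\begin{proposition}\label{prop:lip}
For every outcome, $g$ is $2^{11}$-Lipschitz.
\end{proposition}

\begin{proof}
Let $z\ne z'$, $\delta:=\rho(z,z')$ and $\tau:=301\delta$. The scales $r<\delta$
contribute at most $\sum_{r<\delta}r\le2\delta$ to $g(z)-g(z')$. For $r\ge\delta$ we claim
that
\begin{equation}\label{eq:onescale}
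g_r(z)-g_r(z')\le2\tau\big(v(z,602r)-v(z,r/2)\big).
\end{equation}
This is clear if $g_r(z)=0$. Otherwise let $c$ attain the maximum in $g_r(z)$, and put
$a:=a_{c,r}(z)$. By Lemma~\ref{le:local} we have $\rho(z,c)<3r$, so $a\le300r$. Since
$a_{c,r}(z')\le a+300\delta$, the ball $B(z',s+a_{c,r}(z'))$ is contained in
$B(z,s+a+\tau)$. Therefore
\begin{align*}
g_r(z)-g_r(z')&\le r\big(t_{c,r}(z')-t_{c,r}(z)\big)\\
&\le2\int_{r/2}^{r}\big(v(z,s+a+\tau)-v(z,s+a)\big)\,ds\\
&=2\int_0^{\tau}\big(v(z,r+a+u)-v(z,r/2+a+u)\big)\,du .
\end{align*}
As $r+a+\tau\le602r$, this proves \eqref{eq:onescale}.

Because $602r\le16^3\cdot r/2$ and $0\le v\le1$, telescoping gives
\[
\sum_{r\in\cR}\big(v(z,602r)-v(z,r/2)\big)
\le\sum_{r\in\cR}\big(v(z,16^3r/2)-v(z,r/2)\big)\le3 .
\]
Thus $g(z)-g(z')\le2\delta+6\tau=1808\,\delta$. Exchanging $z$ and $z'$ completes the
proof.
\end{proof}

\subsection{The Density at a Point}

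\begin{proposition}\label{prop:density}
Let $x\in X$ and $r\in\cR$ satisfy $\mu(x,256r)\ge2\mu(x,3r)$. Then there is an active
center within distance $2r$ of $x$, and $g_r(x)$ has a density bounded by
\[
\frac{3}{\theta\,r\,v(x,r)} .
\]
\end{proposition}

\begin{proof}
We drop the index $r$ and write $t_c:=t_{c,r}(x)$. Let $J$ be the set of active centers
$c$ with $\rho(x,c)<3r$, and let $c_0$ be a center as in (C2). From
$B(c_0,r)\subseteq B(x,3r)$ and $B(x,256r)\subseteq B(c_0,260r)$ we see that $c_0$ is
active, so $c_0\in J$. Since $a_{c_0}(x)=0$, we have
\[
t_{c_0}\le v(x,r)\le v(c_0,r)\le H_{c_0}
\qquad\text{and}\qquad t_c\ge t_{c_0}\quad\text{for all }c\in J .
\]
Hence $g_r(x)=rZ$, where
\[
Z:=\max_{c\in J}(H_c-t_c)\ge u_0:=v(x,r)-t_{c_0}\ge0 .
\]
Moreover, $u+t_c\ge v(x,r)$ whenever $u\ge u_0$ and $c\in J$.

For $s$ in the range of $H_c$ we have
$\Prob(H_c>s)=(\mu(c,r)s^{-1/\theta}-\kappa_c)/(1-\kappa_c)$. The density $\varphi_c$ of
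$H_c$ there is
\[
\varphi_c(s)=\frac{\mu(c,r)\,s^{-1/\theta}}{\theta s\,(1-\kappa_c)}
=\frac1{\theta s}\Big(\Prob(H_c>s)+\frac{\kappa_c}{1-\kappa_c}\Big).
\]
Outside the range it vanishes. Thus
$\varphi_c(s)\le(\Prob(H_c>s)+2\kappa_c)/(\theta s)$ for all $s>0$.

By independence, the density of $Z$ at $u\ge u_0$ is
\begin{multline*}
\sum_{c\in J}\varphi_c(u+t_c)\prod_{c'\in J\setminus\{c\}}\Prob(H_{c'}\le u+t_{c'})\\
\le\frac1{\theta\,v(x,r)}\Big(\Prob\big(H_c>u+t_c\text{ for exactly one }c\in J\big)
+2\sum_{c\in J}\kappa_c\Big).
\end{multline*}
For $c\in J$ we have $B(c,r)\subseteq B(x,4r)\subseteq B(c,260r)$. So
$\kappa_c\le\mu(c,r)/\mu(x,4r)$, and (C1) gives $\sum_{c\in J}\kappa_c\le1$. The density
of $Z$ is therefore at most $3/(\theta\,v(x,r))$.
\end{proof}

\section{The Embedding}\label{sec:embedding}

We prove a weighted form of Theorem~\ref{th:intro-main}. From now on $\cE$ is the set of
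all pairs of $X$.

\begin{theorem}\label{th:weighted}
Let $d\ge1$ be an integer and let $w\colon\cE\to[0,1]$ satisfy $\sum_ew(e)\le1$. Then there
are $1$-Lipschitz functions $f_1,\dots,f_d\colon X\to\R$ such that for every pair
$e=\{x,y\}$
\[
\frac1d\sum_{i=1}^d|f_i(x)-f_i(y)|\ge\frac{w(e)^{1/d}}{2^{44}\,d}\,\rho(x,y).
\]
\end{theorem}

Replacing $w$ by $\frac12(w+|\cE|^{-1})$ lowers no value $w(e)^{1/d}$ by a factor of more
than $2$. We may therefore assume that all weights are positive, provided that we prove
the theorem with $2^{43}$ in place of $2^{44}$. We use Section~\ref{sec:function} with
\[
\mu(\{x\}):=\frac12\sum_{e\ni x}w(e),\qquad\theta:=\frac1{11d},
\]
and we put $\Lambda:=2^{11d}$, so that $\Lambda^\theta=2$.

\subsection{Choosing a Scale for Each Pair}

\begin{lemma}\label{le:scale}
For every pair $e$ we can name its points $x=x_e$ and $y=y_e$, and choose a scale
$r=r_e\in\cR$ and an integer $j=j(e)\ge0$, such that
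\begin{enumerate}
\item[(a)] $6r<\rho(x,y)\le96\cdot16^j\,r$;
\item[(b)] $\mu(x,256r)\ge2\mu(x,3r)$;
\item[(c)] $\mu(x,r)>\Lambda^{-j-1}$ and $\mu(x,16r)\le\Lambda^{1-j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r_0\in\cR$ be such that the distance of the two points lies in $(6r_0,96r_0]$. Name
them so that $\mu(x,3r_0)\le\mu(y,3r_0)$. These two balls are disjoint and contained in
$B(x,99r_0)$, so (b) holds for $r_0$.

Let $k\ge0$ be minimal such that $r:=16^{-k}r_0$ satisfies
\[
\mu(x,16r)\le\Lambda\,\mu(x,r).
\]
Such a $k$ exists because sufficiently small balls around $x$ contain only $x$. If
$k\ge1$, then minimality gives $\mu(x,256r)>\Lambda\,\mu(x,16r)\ge2\mu(x,3r)$. Thus (b)
holds in all cases.

Define $j\ge0$ by $\Lambda^{-j-1}<\mu(x,r)\le\Lambda^{-j}$. Then (c) holds. By minimality
of $k$ again,
\[
1\ge\mu(x,16r_0)\ge\Lambda^k\mu(x,16r)>\Lambda^{k-j-1}.
\]
Hence $k\le j$, and (a) follows.
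\end{proof}

We fix these choices. The next lemma shows that the pairs of high level whose repair can
affect a given point have very little weight.

\begin{lemma}\label{le:load}
Let $z\in X$ and $j\ge0$. The pairs $e$ with $j(e)=j$ and $\rho(z,x_e)<6r_e$ have total
weight at most $2\Lambda^{1-j}$.
\end{lemma}

\begin{proof}
Suppose that there are such pairs, and let $e^*$ be one with the largest scale. For each of
them, $x_e$ lies in $B(x_{e^*},12r_{e^*})$. By the definition of $\mu$, the pairs that
meet a set $Y\subseteq X$ have total weight at most $2\mu(Y)$. The weight in question is
thus at most $2\mu(x_{e^*},16r_{e^*})$, and Lemma~\ref{le:scale}(c) applies.
\end{proof}

\subsection{Separating All Pairs}

\begin{proof}[Proof of Theorem~\ref{th:weighted}]
Let $g^1,\dots,g^d$ be independent copies of $g$, built from variables $U^i_{c,r}$. For a
pair $e$ write $x=x_e$, $y=y_e$, $j=j(e)$, and let $A_e$ be the event
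\[
\sum_{i=1}^d|g^i(x)-g^i(y)|<d\,\eta_e,
\qquad\text{where }\eta_e:=2^{-28}\,\theta\,w(e)^{1/d}\rho(x,y).
\]
Let $S(e)$ consist of all variables $U^i_{c,r}$ with $\rho(c,x)<3r$ or $\rho(c,y)<3r$. Let
$P(e)$ consist of the variables $U^i_{c,r_e}$ with $\rho(c,x)<3r_e$. In both sets $i$
ranges over $1,\dots,d$. By Lemma~\ref{le:local}, $A_e$ is determined by $S(e)$. By
Lemma~\ref{le:scale}(b) and Proposition~\ref{prop:density}, $P(e)$ is not empty.

Fix the values of all variables outside $P(e)$. Since $\rho(x,y)>6r_e$, this fixes every
$g^i(y)$. It also fixes $g^i_r(x)$ for all $r\ne r_e$. The remaining terms $g^i_{r_e}(x)$
depend only on $P(e)$ and are independent for different $i$. By
Lemma~\ref{le:scale}(c) we have $v(x,r_e)>2^{-j-1}$. So
Proposition~\ref{prop:density} and Lemma~\ref{le:scale}(a) show that each difference
$g^i(x)-g^i(y)$ has a density bounded by
\[
\frac{3\cdot2^{j+1}}{\theta\,r_e}\le\frac{576\cdot32^{j}}{\theta\,\rho(x,y)} .
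\]
The $\ell_1$-ball of radius $d\eta_e$ in $\R^d$ has volume
$(2d\eta_e)^d/d!\le(6\eta_e)^d$, and $6\cdot576<2^{12}$. Hence the conditional probability
of $A_e$ is at most
\[
\pi(e):=2^{-16d}\,b^{\,j(e)}\,w(e),\qquad\text{where }b:=2^{5d}.
\]

We check \eqref{eq:conditions}. The first sum is at most $2^{-16d}\le1/4$. If $e'\to e$,
then some center is at distance less than $3r_{e'}$ both from $x_{e'}$ and from one of the
two points $z$ of $e$. So $\rho(z,x_{e'})<6r_{e'}$ for this $z$. We apply
Lemma~\ref{le:load} to both points of $e$ and use $b^2/\Lambda=2^{-d}$:
\[
\sum_{e'\colon e'\to e}b^{j(e')}\pi(e')
\le2\sum_{j\ge0}2^{-16d}\,b^{2j}\cdot2\Lambda^{1-j}
=4\cdot2^{-5d}\sum_{j\ge0}2^{-dj}\le\frac14 .
\]

By Lemma~\ref{le:resample} there is an outcome in which no $A_e$ occurs. For this outcome
put $f_i:=2^{-11}g^i$. These functions are $1$-Lipschitz by Proposition~\ref{prop:lip},
and for every pair
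\[
\frac1d\sum_{i=1}^d|f_i(x)-f_i(y)|\ge2^{-11}\eta_e
=\frac{w(e)^{1/d}}{11\cdot2^{39}\,d}\,\rho(x,y)
\ge\frac{w(e)^{1/d}}{2^{43}\,d}\,\rho(x,y).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:pairs}
Let $p\in[1,\infty]$ and let $m\ge1$ pairs of $X$ be given. There is a $1$-Lipschitz map
$f\colon X\to\ell_p^d$ such that
\[
\|f(x)-f(y)\|_p\ge\frac{\rho(x,y)}{2^{44}\,d\,m^{1/d}}
\]
for each given pair $\{x,y\}$. In particular, $X$ embeds into $\ell_p^d$ with distortion at
most $2^{44}\,d\,n^{2/d}$.
\end{corollary}

\begin{proof}
Give weight $1/m$ to the given pairs and weight $0$ to the others, and put
$f:=d^{-1/p}(f_1,\dots,f_d)$. Then $\|f(x)-f(y)\|_p$ lies between the mean and the maximum
of the numbers $|f_i(x)-f_i(y)|$. For the last claim take all $\binom n2\le n^2$ pairs.
\end{proof}

The procedure in the proof of Lemma~\ref{le:resample}, applied to the events above, is the
precise form of Algorithm~\ref{alg}. It succeeds with probability at least $1/2$. When all
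pairs have weight $1/\binom n2$, every point has mass $1/n$. All levels then satisfy
$\Lambda^j\le n$, so the procedure makes at most $2n^{5/11}+1$ steps.

\section{Matching Lower Bounds}\label{sec:lower}

We use three classical theorems; see~\cite{MatBU} for the two topological ones.
\begin{itemize}
\item \emph{Kirszbraun:} a $1$-Lipschitz map from a subset of a Euclidean space to
Euclidean $\R^d$ extends to a $1$-Lipschitz map on the whole space.
\item \emph{Van Kampen--Flores:} every continuous map from the $k$-skeleton of the
$(2k+2)$-dimensional simplex to $\R^{2k}$ identifies two points of disjoint faces.
\item \emph{Borsuk--Ulam:} every continuous map $S^d\to\R^d$ identifies two antipodal
points.
\end{itemize}
The first proposition is due to Matou\v{s}ek. We include a proof for completeness.

\begin{proposition}[\cite{Mat}]\label{prop:flores}
Fix $k\ge1$. For large $n$ there is an $n$-point subset of $\R^{2k+3}$ whose embeddings
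into $\R^{2k}$ all have distortion $\Omega(n^{1/k})$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the $k$-skeleton of the convex hull of the standard basis of $\R^{2k+3}$.
Points of disjoint faces are at distance at least $\gamma:=\sqrt{2/(k+1)}$. Choose
$X\subset\Sigma$ with $n$ points such that every point of $\Sigma$ is within
$h=O(n^{-1/k})$ of $X$.

A $1$-Lipschitz map $f\colon X\to\R^{2k}$ extends to a $1$-Lipschitz map on $\Sigma$, which
identifies two points $u,u'$ of disjoint faces. Take $x,x'\in X$ within $h$ of $u,u'$. Then
$|f(x)-f(x')|\le2h$, while $|x-x'|\ge\gamma-2h$.
\end{proof}

With $d=2k$, this and Corollary~\ref{cor:pairs} prove Corollary~\ref{cor:even}. The same
argument on the sphere treats prescribed pairs. All norms on $\R^d$ are equivalent, so it
suffices to consider the Euclidean one.

\begin{proposition}\label{prop:borsuk}
Fix $d\ge1$. For large $m$ there is a finite set $X\subset\R^{d+1}$ with at most $m$ given
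pairs such that every $1$-Lipschitz map $X\to\R^d$ shrinks one of these pairs by a factor
$\Omega(m^{1/d})$.
\end{proposition}

\begin{proof}
Choose $Y\subset S^d$ with $m$ points such that every point of $S^d$ is within
$h=O(m^{-1/d})$ of $Y$. Let $X:=Y\cup(-Y)$, with the pairs $\{y,-y\}$ given. A
$1$-Lipschitz extension of $f\colon X\to\R^d$ identifies two points $u$ and $-u$ of $S^d$.
For $y\in Y$ within $h$ of $u$ we get $|f(y)-f(-y)|\le2h$, while $|y-(-y)|=2$.
\end{proof}

\section{Linear Maps}\label{sec:linear}

Finally we show that part of the logarithmic loss of random projections is incurred by
every linear map, even one chosen with knowledge of the point set.

\begin{theorem}\label{th:linear}
Fix $d\ge5$. For large $n$ there is an $n$-point subset $X$ of a Euclidean space such that
every linear map to $\R^d$ has distortion $\Omega\big(n^{2/d}(\log n)^{1/2-2/d}\big)$ on
$X$.
\end{theorem}

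\begin{proof}
For an integer $q\ge1$, let $Q\subset\R^{d+1}$ contain, for each $a\in\{1,\dots,d+1\}$,
\begin{itemize}
\item all vectors with $a$-th coordinate $1$ and the others in $q^{-1}\Z\cap[-1,1]$;
\item all vectors with $a$-th coordinate $0$ and the others in $-q^{-2}\{0,\dots,q-1\}$.
\end{itemize}
Then $Q$ has at most $(d+1)(4q)^d$ points. By division with remainder, every vector with
one coordinate $1$ and the others in $q^{-2}\Z\cap[-1,1]$ is a difference of two points
of~$Q$.

A linear map $L\colon\R^{d+1}\to\R^d$ has a kernel vector $y$ with $y_a=\|y\|_\infty=1$ for
some $a$. Rounding the other coordinates gives a difference $z$ of two points of $Q$ with
$|z|\ge1$ and $|z-y|\le\sqrt d\,q^{-2}$. In terms of the operator norm,
\begin{equation}\label{eq:kernel}
|Lz|\le\sqrt d\,q^{-2}\,\|L\|\,|z| .
\end{equation}

Now put
\[
N:=\Big\lfloor\frac{\log_5(n/4)}{d+1}\Big\rfloor,\qquad
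q:=\Big\lfloor\frac14\Big(\frac{n}{2(d+1)N}\Big)^{1/d}\Big\rfloor,
\]
and write $\R^{N(d+1)}$ as the orthogonal sum of subspaces $E_1,\dots,E_N$ of dimension
$d+1$. Let $X$ contain a copy of $Q$ in each $E_i$, the origin, and a $\frac12$-net of the
unit sphere with at most $5^{N(d+1)}\le n/4$ points. These are at most $n$ points. Add
arbitrary ones to reach exactly $n$.

Let $T$ be a linear map to $\R^d$, scaled to be $1$-Lipschitz on $X$. Then $|Tu|\le1$ on
the net, so $\|T\|\le1+\frac12\|T\|$, that is, $\|T\|\le2$. As $T$ has rank at most $d$,
its squared Hilbert--Schmidt norm is at most $4d$. Hence the restriction of $T$ to some
$E_i$ has operator norm at most $2\sqrt{d/N}$. Applying \eqref{eq:kernel} to this
restriction, we see that the distortion of $T$ on $X$ is at least
\[
\frac{q^2\sqrt N}{2d}=\Omega\big((n/N)^{2/d}\sqrt N\big).
\]
Since $N=\Theta(\log n)$, the theorem follows.
\end{proof}

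\section{Conclusion}

In every fixed even dimension, the van Kampen--Flores obstruction gives the worst case up
to a constant factor, both for Euclidean point sets and for arbitrary metrics. For
prescribed pairs, the Borsuk--Ulam obstruction does so in every fixed dimension. In odd
dimension $d\ge3$ our argument does not determine the order of $D_d(n)$, and by
Proposition~\ref{prop:borsuk} a better upper bound cannot depend on the number of pairs
alone. We also do not know whether the factor $d$ in Theorem~\ref{th:intro-main} is needed
between the two ends of the range. For $p\in\{1,2\}$ it is needed when $d$ is of order
$\log n$, by~\cite{LLR}.

\end{document}
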